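\documentclass[reqno]{amsart}
\usepackage[a4paper,body={16cm,23cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\CJ}{D_{\mathrm{CJ}}}
\newcommand{\kb}{\bar\kappa}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Div}{div}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\par\smallskip\noindent}

\title{Weak detonations and shocks near thermal explosion singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

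\begin{document}

\begin{abstract}
We prove Zel'dovich's criterion for spontaneous reaction waves for the compressible Euler equations with one-step Arrhenius kinetics, in every space dimension and without symmetry assumptions. At large activation energy, small smooth disturbances ignite along the blow-up surface of a semilinear induction problem. Near any point where this blow-up is of regular ODE type, the outcome is decided by the speed of the surface. Above the Chapman--Jouguet speed, solutions stay smooth and converge to a weak detonation. Below it, a shock forms inside the reaction zone. Regular blow-up is shown to be stable under perturbations of the data, and every supersonic germ of a surface occurs. The proofs use a linear combination of the unknowns as time coordinate, which allows the induction zone, the exponentially thin reaction zone and the formation of the shock to be treated by one energy estimate.
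\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Spontaneous reaction waves}
The subject of this paper is the transition by which a smooth and almost uniform combustible gas develops a detonation front or a shock. We work with the reactive Euler equations for an ideal gas,
\begin{equation}\label{euler}
D_t\rho+\rho\Div u=0,\quad \rho D_tu+\nabla p=0,\quad D_tp+\gamma p\Div u=h\rho KY,\quad D_tY=-KY,
\end{equation}
on a flat torus $\T^d$ of any size, $d\ge1$, with the Arrhenius rate
\[
K=\frac\eps h\exp\Bigl(\frac1\eps\Bigl(1-\frac1T\Bigr)\Bigr),\qquad T=\frac p\rho .
\]
Here $D_t=\partial_t+u\cdot\nabla$, $\gamma>1$, $Y$ is the mass fraction of the reactant, $h/(\gamma-1)>0$ is the heat release, and $1/\eps$ is the activation energy. The prefactor in $K$ makes the induction time the unit of time.

Disturbances of size $\eps$ change $K$ by a factor of order one. We therefore write
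\begin{equation}\label{scale}
p=1+\eps P,\quad u=\eps v,\quad p/\rho^\gamma=e^{\eps S},\quad Y=e^{-\eps m/h},\qquad W=(P,v,S,m),
\end{equation}
and prescribe smooth data $W|_{t=0}=W_0$ independent of $\eps$. Setting $\eps=0$ gives the \emph{induction equations} of Clarke \cite{Clarke},
\begin{equation}\label{ind}
\partial_tP+\gamma\Div v=e^\theta,\quad \partial_tv+\nabla P=0,\quad \partial_tS=\partial_tm=e^\theta,\qquad \theta=\frac{S+(\gamma-1)P}\gamma .
\end{equation}
Their sound speed is $\sqrt\gamma$. The maximal smooth solution ends on a graph $t=\psi(x)$, the \emph{ignition front}, whose speed is $1/|\nabla\psi|$. Since $K$ is bounded for $\eps>0$, blow-up for \eqref{ind} only says that the approximation fails there. The problem is to determine what the solution of \eqref{euler} does instead.

Zel'dovich and collaborators \cite{ZLMS,Z80} observed that portions of gas igniting one after another produce a \emph{spontaneous wave}, which is not carried by any signal. They proposed that its fate is decided by comparing its speed with the Chapman--Jouguet speed
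\[
\CJ=\sqrt{\gamma+(\gamma+1)h/2}+\sqrt{(\gamma+1)h/2}.
\]
This \emph{gradient mechanism} is a standard explanation for the onset of detonation at hot spots. The following theorem confirms the criterion. Its precise form consists of Theorems \ref{thm:fronts}, \ref{thm:weak} and \ref{thm:shock}. The word \emph{regular} refers to ODE-type blow-up along a smooth supersonic front; see Definition \ref{def:reg}.

\begin{thm}[Informal version]\label{thm:informal}
Suppose that the ignition front is regular at $x_0$, and let $D=1/|\nabla\psi(x_0)|\in(\sqrt\gamma,\infty]$.
\begin{enumerate}
\item If $D>\CJ$, then for small $\eps$ the solution of \eqref{euler} is smooth in a fixed neighbourhood of $(\psi(x_0),x_0)$. As $\eps\searrow0$, it converges there to a weak detonation with front $t=\psi(x)$.
\item If $D<\CJ$, then for small $\eps$ the solution stays bounded, but $\Div u\to-\infty$ at a point which tends to $(\psi(x_0),x_0)$. This shock forms while a definite fraction of the reactant is still unburnt.
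\end{enumerate}
Both alternatives are open conditions on $W_0$, and both occur for every $d$, $\gamma$ and $h$.
\end{thm}

The threshold can be read off from plane waves. For a wave depending on $t-\xi\cdot x$ that runs into the state $(p,u,\rho,Y)=(1,0,1,1)$, put $a=|\xi|^2<1/\gamma$ and $\pi=p-1$. The conservation laws confine the state to the \emph{Rayleigh line}
\begin{equation}\label{rayleigh}
u=\pi\xi,\qquad \frac1\rho=1-a\pi,\qquad h(1-Y)=\Lambda(\pi):=(1-\gamma a)\pi-\frac{\gamma+1}2a\pi^2 .
\end{equation}
If $|\xi|<1/\CJ$, then $\Lambda$ reaches $h$ at a first value $\pi_+$, with $\Lambda'(\pi_+)>0$. We write $U_+(\xi)$ for the corresponding burnt state $(p,u,\rho)$. The jump to $U_+(\xi)$ is a \emph{weak detonation}: it is supersonic relative to the gas on both sides. If $|\xi|>1/\CJ$, then $\Lambda$ has a maximum smaller than $h$. The flow becomes sonic there with $Y>0$, and the plane wave cannot be continued.

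The closest earlier work is formal or numerical. Matched asymptotics for the hot spot were developed by Jackson, Kapila and Stewart \cite{JKS}. The picture in Theorem \ref{thm:informal} was obtained in plane symmetry by Dold and Kapila \cite{DK} and by Short and Dold \cite{SD}, and it was studied numerically in \cite{KSQH}. The rigorous results on ignition known to us concern the induction equations alone: see \cite{BE,Bressan} for blow-up, and \cite{Kich} for Fuchsian constructions with a prescribed front. For \eqref{euler} itself there are global entropy solutions in one dimension under a restriction on the total variation \cite{CW}. For viscous models, weak detonation profiles exist only for distinguished parameter values; see \cite{HHLZ} and its references. To our knowledge, neither alternative of Theorem \ref{thm:informal} had been proved, even for $d=1$. Shock formation without symmetry is well developed for the non-reactive equations \cite{Christodoulou,BSV,LS,KWYY}, but those results do not apply to a source term of size $e^{c/\eps}$.

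We do not claim that every ignition front is regular. We also do not treat $D=\CJ$, or the evolution of the shock after it has formed.

\subsubsection*{Level set coordinates and Fuchsian expansions}
The main difficulty is that the reaction zone has width $e^{-c/\eps}$, while \eqref{ind} approximates the solution only up to powers of $\eps$. An approximate solution built from $\psi$ therefore puts the reaction zone in the wrong place. We avoid this by letting the solution define the coordinates. The model equation
\[
\partial_tw+w\partial_xw=\eps e^{w/\eps}
\]
shows how this works. With $w$ as independent variable, it becomes
\[
\partial_wt=\eps^{-1}e^{-w/\eps}(1-w\,\partial_xt).
\]
For $w\gg\eps$, the function $t(w,x)$ is frozen at some $\psi(x)$, and it remains smooth when $w\psi'(x)$ passes through $1$. There $\partial_wt$ changes sign, so $\partial_tw$ blows up.

For \eqref{euler} we use $s=P+m$ as time. Its level sets turn out to be spacelike exactly as long as $\partial_st>0$. We prove an energy estimate whose rate of growth does not depend on the number of derivatives. Interpolation then shows that the derivatives along the level sets are negligible, so that the solution follows \eqref{rayleigh} at each point. The same estimate reaches the shock, and no eikonal function is needed.

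Several ingredients come from elsewhere. Parametrising the front by a reaction variable is used formally and numerically in \cite{SD}, and a matter field serves as time coordinate in \cite{BO2}. The interpolation scheme is the one used for big bang singularities by Fournodavlos, Rodnianski and Speck \cite{FRS}. The good unknown, and the description of a shock as a fold of a smooth parametrised solution, are due to Alinhac \cite{A89,A99}. To construct regular fronts, we improve a leading order term and then solve from times approaching the singular one, as in the Fuchsian existence theory of Beyer and Oliynyk \cite{BO1}; see also \cite{BL,Kich}.

\subsubsection*{Outline of the paper}
Section \ref{sec:layer} derives the level set equations and solves them uniformly in $\eps\ge0$; the result is Theorem \ref{thm:layer}. Section \ref{sec:appl} applies it with $\eps=0$ to the stability of regular fronts, and with $\eps>0$ to the two alternatives above. Appendix \ref{app} records the standard facts on symmetric hyperbolic systems that we use.

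\section{The level set equations and the reaction layer}\label{sec:layer}

\subsection{Preliminaries}

\subsubsection{The scaled system}
Put $y=\eps W$ and $\theta=\eps^{-1}(1-1/T)$, where $T=p^{(\gamma-1)/\gamma}e^{\eps S/\gamma}$. Then \eqref{euler} is the symmetric hyperbolic system
\begin{equation}\label{sys}
A^0(y)\partial_tW+A^i(y)\partial_iW=e^\theta G(y),
\end{equation}
where
\[
A^0=\operatorname{diag}\Bigl(\frac1{\gamma p},\rho I,1,1\Bigr),\quad
\xi_iA^iV=(u\cdot\xi)A^0V+(\xi\cdot V^v,\xi V^P,0,0),\quad
G=\Bigl(\frac Y{\gamma T},0,\frac YT,1\Bigr).
\]
It depends smoothly on $\eps$ and reduces to \eqref{ind} at $\eps=0$. We split vectors as $V=(V',V^m)$. The matrices $A^\mu$ are block diagonal for this splitting, and $A^\mu$ and $\theta$ depend only on $W'$. All $W$-derivatives of $\theta$ of positive order are bounded, uniformly in $\eps\le1$, while $y'$ stays in a compact set of physical states. We write $e_m=(0,0,0,1)$ and $\ell\cdot V=V^P+V^m$.

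\subsubsection{Lenses}
A graph $t=\varphi(x)$ is \emph{spacelike} for a solution if $A^0-\partial_i\varphi A^i>0$ along it. A \emph{lens} is a compact set $\{\varphi_0(x)\le t\le\varphi_1(x)\}$ on which a smooth solution is given, where $\varphi_0$ is smooth, $\varphi_1$ is Lipschitz, and both graphs are uniformly spacelike along the set. By Lemma \ref{lem:std}(ii), solutions with the same data agree on the intersection of their lenses. Hence a finite union of lenses based at $t=0$ is again a lens. Balls are closed unless stated otherwise.

\subsection{The level set equations}
Suppose that $s=\ell\cdot W$ is increasing in $t$, and regard $W$ and $t$ as functions of $(s,x)$. For the rest of Section \ref{sec:layer}, $\partial_i$ and $\nabla$ are taken at fixed $s$. Set
\[
J=\partial_st,\quad \xi=\nabla t,\quad N=e^{-\theta},\quad j=J/N,\quad Q=N\nabla W,\quad \Ac=A^0-\xi_iA^i .
\]
Multiplying \eqref{sys} by $J$ gives
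\begin{equation}\label{hod}
\Ac\,\partial_sW+JA^i\partial_iW=Je^\theta G,\qquad \ell\cdot W=s .
\end{equation}
Thus $\Ac\,\partial_sW=j\tilde G$ and $\ell\cdot\partial_sW=1$, where $\tilde G=G-A^iQ_i$. This is a linear system for $(\partial_sW,j)$. With
\[
\beta=1-u\cdot\xi,\quad \kappa=\frac\beta{\gamma p}-\frac{|\xi|^2}{\rho\beta},\quad g=\tilde G^P+\frac{\xi\cdot\tilde G^v}{\rho\beta},\quad \Delta=g+\frac{\kappa\tilde G^m}\beta,
\]
its unique solution for $\beta,\Delta>0$ is $\partial_sW=F(y,\xi,Q)$, $j=j(y,\xi,Q)$, where
\begin{equation}\label{Fj}
j=\frac\kappa\Delta,\quad F^P=\frac g\Delta,\quad F^v=\frac{\xi F^P+j\tilde G^v}{\rho\beta},\quad F^S=\frac{j\tilde G^S}\beta,\quad F^m=1-F^P .
\end{equation}
The number $\kappa$ is the Schur complement of the $(P,v)$-block of $\Ac$. Consequently
\[
\Ac>0\iff\kappa>0\iff J>0 .
\]
A smooth solution of \eqref{hod} with $\kappa>0$ therefore defines a smooth solution of \eqref{sys} whose level sets are spacelike. We note that, with $a=|\xi|^2$,
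\[
F_0(\xi):=F(0,\xi,0)=\frac{(1,\xi,1-\gamma a,1-\gamma a)}{2-\gamma a}.
\]

For constant $\xi$ with $a<1/\gamma$, let $y_\xi(\sigma)$ solve $dy/d\sigma=F(y,\xi,0)$ with $y(0)=0$. This curve is the Rayleigh line \eqref{rayleigh}, parametrised by $\sigma=\pi-h\log Y$. Indeed, along \eqref{rayleigh},
\begin{equation}\label{onray}
\rho\beta=1,\quad \kappa=\frac{\Lambda'}{\gamma p},\quad \Delta=\frac{Y+\Lambda'}{\gamma T},\quad \frac{d\sigma}{d\pi}=1+\frac{\Lambda'}Y,\quad T-1=\pi(1-a-a\pi),
\end{equation}
and a row-by-row check gives $\Ac\,dy/d\pi=(\beta\Lambda'/Y)G$.

Fix $\xi_*$ with $|\xi_*|<\gamma^{-1/2}$ and $|\xi_*|\ne1/\CJ$, and write $y_*=y_{\xi_*}$. There are two cases.
\begin{itemize}
\item In the \emph{fast case} $|\xi_*|<1/\CJ$, the curve exists on $I=[0,\infty)$, and $\pi\nearrow\pi_+$.
\item In the \emph{slow case} $|\xi_*|>1/\CJ$, the curve reaches the sonic point $\Lambda'=0$ at a finite value $\sigma_*$, where $Y>0$. It continues smoothly past this point. We take $I=[0,\bar\sigma]$ with $\bar\sigma$ slightly larger than $\sigma_*$.
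\end{itemize}
Set $W_*(s)=\eps^{-1}y_*(\eps s)$, which means $sF_0(\xi_*)$ when $\eps=0$, and
\[
\Phi(s)=\frac s{1+\eps s}.
\]
We only use the range $1\le s\le\eps^{-3}$. There $s\le8\Phi^3$, so that $e^{-c\Phi}$ absorbs every power of $s$, uniformly in $\eps$.

\begin{lemma}\label{lem:tube}
There are $\delta_0,c,c_0>0$ such that the following hold if $\sigma\in I$ and $|y-y_*(\sigma)|,|\xi-\xi_*|,|Q|\le\delta_0$.
\begin{enumerate}[(a)]
\item We have $p,\rho,\beta,\Delta\ge c$, $\kappa<1$ and $|\xi|<\gamma^{-1/2}$. The functions $A^\mu,G,T,F,j$ are bounded with all their derivatives. If $\kappa>0$, then $\Ac\ge c\kappa$.
\item The functions $Y$ and $F(y,\xi,0)-e_m$, and all their $(y,\xi)$-derivatives, are $O(e^{-\sigma/h})$.
\item In the fast case, $\kappa\ge c$. In the slow case, $F^P\ge c$ and $|\xi|\ge c$. Moreover, in the slow case there is $\sigma_1\in(0,\sigma_*)$ such that $\kappa\ge c$ for $\sigma\le\sigma_1$, $\partial_y\kappa\cdot F\le-2c$ for $\sigma\ge\sigma_1$, and $\kappa<0$ for $\sigma=\bar\sigma$.
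\item If $\eps s\in I$ and $|W-W_*(s)|\le\delta_0\Phi(s)$, then $c_0\Phi(s)\le\theta(W)\le s/c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients depend on $y$ only through $(y',Y)$, which ranges over a compact set. So (a) and (c) follow from \eqref{Fj}, \eqref{onray} and continuity; note that $\Lambda''<0$ in the slow case. At $Q=0$, each component of $F-e_m$ in \eqref{Fj} contains the factor $Y$, and $Y=e^{(\pi-\sigma)/h}$ on the curve. This gives (b).

Up to the sonic point, $a\pi\le(1-\gamma a)/(\gamma+1)$, and so $1-a-a\pi\ge(\gamma-a)/(\gamma+1)>0$. Also $\pi\ge c\sigma/(1+\sigma)$. Hence $\theta(W_*)\ge2c_0\Phi$ for a small $c_0$. The lower bound in (d) follows because $\theta$ is uniformly Lipschitz. The upper bound follows in the same way from $T-1\le\pi\le C\sigma$.
\end{proof}

\subsection{The layer problem}
We solve \eqref{hod} on the shrinking balls $B(s)$ with centre $x_0$ and radius $r(s)=r+r/s$. Norms at time $s$ are taken over $B(s)$. The deviation from the Rayleigh equation is measured by
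\[
\Ec=F(y,\xi,Q)-F(y,\xi,0).
\]
For data $(W,t)$ given at $s=s_0$ on $B_{2r}(x_0)$, we put $M_k=\norm{\nabla t}_{C^k}+s_0^{-1}\norm W_{C^k}$.

\begin{thm}[The reaction layer]\label{thm:layer}
There are constants $\delta_1,C_0>0$ and an integer $k_0$, depending only on $d,\gamma,h,\xi_*$, with the following property. Given $\delta\in(0,\delta_1]$, $r>0$ and $M>0$, let $s_0$ be sufficiently large and let $0\le\eps\le\delta/s_0$, with $\eps>0$ in the slow case. Suppose that smooth data at $s=s_0$ satisfy
\begin{equation}\label{data}
\ell\cdot W=s_0,\qquad |\nabla t-\xi_*|\le\delta,\qquad |W-s_0F_0(\xi_*)|\le\delta s_0,\qquad M_{k_0}\le M .
\end{equation}
Then \eqref{hod} has a smooth solution with $\kappa>0$ for $s_0\le s<s_*$, $x\in B(s)$. For each $s'<s_*$, the image of the part $s\le s'$ in the $(t,x)$-variables is a lens. The solution satisfies
\[
|\xi-\xi_*|\le2\delta,\qquad |W-W_*(s)|\le C_0\delta\Phi,\qquad \norm{t(s)-t(s_0)}_{C^3}\le\delta .
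\]
\begin{enumerate}
\item In the fast case, $s_*=\eps^{-3}$, which means $s_*=\infty$ if $\eps=0$. For $\eps>0$, the conclusions include $s=s_*$. For every $n$,
\begin{equation}\label{fastbd}
\norm J_{C^{n+1}}+\norm\Ec_{C^n}\le C_ns^{-3},\qquad \norm{\nabla W}_{C^n}\le C_n\Phi .
\end{equation}
Here $C_n$ depends on $r$, $M$ and finitely many $M_k$, but not on $\eps$ or $s_0$.
\item In the slow case, $|\eps s_*-\sigma_*|\le C_0\delta$, and $(W,t)$ extends continuously to $s=s_*$. There is $x_*\in B(s_*)$ such that the divergence of $v$ at fixed $t$ tends to $-\infty$ at $(t(s,x_*),x_*)$ as $s\nearrow s_*$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:zero}
At $\eps=0$ the equations do not contain $h$, and $\CJ\to\sqrt\gamma$ as $h\to0$. For the induction equations, part (1) therefore applies to every $|\xi_*|<\gamma^{-1/2}$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:layer}}

\subsubsection{Bootstrap assumptions}
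Consider a smooth solution with $\kappa>0$ on some interval of $s$, and assume that
\begin{equation}\label{boot}
|W-W_*|\le\delta_0\Phi,\qquad |\xi-\xi_*|\le\delta_0,\qquad \norm{\nabla W}_{C^1}\le M'\Phi,\qquad \norm\xi_{C^2}\le M' .
\end{equation}
The constant $M'$ will be chosen depending on $M$. The constants $c,C,C_0,C_1$ depend only on $d,\gamma,h,\xi_*$. Constants $C_k$ may also depend on $k,r,M',M_k$, and exponents $n_k$ depend on $k$ and $d$. None of them depends on $\eps$, $s$ or $s_0$.

By Lemma \ref{lem:tube}(d), $N\le e^{-c_0\Phi}$. For large $s_0$, this gives
\begin{equation}\label{small}
|Q|+|\nabla Q|+N+|\nabla J|\le s^{-3}\le\delta_0 .
\end{equation}
So Lemma \ref{lem:tube} applies with $\sigma=\eps s$, and $j$ is comparable to $\kappa$. Since $|r'|=r/s^2$ and $|J|\le CN\kappa$, every unit vector $\nu$ satisfies
\begin{equation}\label{lateral}
|r'|\Ac+JA^i\nu_i>0
\end{equation}
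for large $s_0$. Hence the lateral boundary of the region is spacelike, which proves the assertion about lenses.

Let $\kb(s)=\min_{B(s)}\kappa$. Consider the slow case with $\eps s\ge\sigma_1$. Along the curves $x=x_0+r(s)z$, $|z|\le1$, Lemma \ref{lem:tube}(c) and \eqref{small} give
\[
\frac{d\kappa}{ds}=\eps\,\partial_y\kappa\cdot F+\partial_\xi\kappa\cdot\nabla J+r'z\cdot\nabla\kappa\le-2c\eps+C(1+rM')s^{-2}\le-c\eps .
\]
The last step holds because $s^{-2}\le\eps^2/\sigma_1^2$ and $\eps\le1/s_0$. Thus $\kb'\le-c\eps$ almost everywhere in this range. Define
\[
\lambda(s)=\Phi'+\frac1s\quad\text{(fast case)},\qquad \lambda(s)=\Phi'+\frac1s+\frac\eps\kb\quad\text{(slow case)}.
\]
In the slow case $\eps s\le\bar\sigma$. It follows, in both cases, that
\begin{equation}\label{rate}
\frac1\kb\le Cs\lambda,\qquad \int_{s_0}^s\lambda\le\Phi+\log s+C+C\log\frac1\kb,\qquad \int_{s'}^s\frac{d\tilde s}{\tilde s^3\,\kb^{1/2}}\le\frac C{s'^2}.
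\end{equation}
In the slow case, the integral of $\eps/\kb$ alone is at most $C+C\log(1/\kb)$.

\subsubsection{The top order estimate}
The point of the next lemma is that $C_1$ does not depend on $k$.

\begin{lemma}\label{lem:top}
Under \eqref{boot}, for every $k>d/2+4$,
\[
\norm{(\nabla W,\xi)}_{H^{k-1}}\le C_ks^{n_k}e^{C_1\Phi}\,\kb^{-C_1-C_k/s_0}.
\]
\end{lemma}

\begin{proof}
For $|\alpha|=k$, put $\tau=\partial^\alpha t$ and $W_t=\partial_sW/J$. The good unknown is
\[
V=V_\alpha=\partial^\alpha W-\tau W_t .
\]
Since $\ell\cdot\partial^\alpha W=0$ and $\ell\cdot W_t=1/J$, we have
\begin{equation}\label{recover}
\tau=-J\,\ell\cdot V,\qquad \partial^\alpha W=V-(\ell\cdot V)F .
\end{equation}
With $H=\sum_{|\alpha|=k}\norm{V_\alpha}_{L^2}$, this gives $\norm{\nabla^kW}_{L^2}\le C_kH$ and $\norm{\nabla^kt}_{L^2}\le C_ke^{-c_0\Phi}H$.

\step{The equation for $V$}
The linearisation of \eqref{sys} at $W$, multiplied by $J$, is $LV=\Ac\,\partial_sV+JA^i\partial_iV+\Bc V$, where
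\[
\Bc V=\eps(\partial_y\Ac[V])F+\eps j(\partial_yA^i[V])Q_i-j(\partial_W\theta[V])G-\eps j\,\partial_yG[V].
\]
Because \eqref{sys} is autonomous, $LW_t=0$. Using \eqref{hod}, we find
\[
L(\tau W_t)=\partial_s\tau\,(e^\theta G-A^i\partial_iW)+\partial_i\tau\,A^i\partial_sW .
\]
Regard the first equation of \eqref{hod} as a relation between the five arguments $W,\xi,\partial_sW,J,\nabla W$, and apply $\partial^\alpha$. The terms in which all $k$ derivatives fall on a single argument add up to $L\partial^\alpha W-L(\tau W_t)$. Hence $LV=R$, where each term of $R$ contains at least two differentiated arguments.

In $R$ we substitute $\partial_sW=F$, $J=Nj$, $\nabla W=Q/N$ and $e^\theta=1/N$. The powers of $N$ cancel. With $X=(W,\xi,Q)$, the remainder $R$ is therefore a sum of uniformly bounded coefficients times products
\[
\partial^{\beta_1}X\cdots\partial^{\beta_l}X,\qquad l\ge2,\quad |\beta_i|\ge1,\quad \textstyle\sum_i|\beta_i|=k .
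\]
Since $\norm{\nabla X}_{L^\infty}\le C_ks$, the Moser product inequality gives $\norm R_{L^2}\le C_ks^k\norm{\nabla X}_{H^{k-2}}$. By the same inequality and interpolation, for $0<\eta\le1$,
\begin{gather*}
\norm{\nabla W}_{H^{k-2}}\le C_k(\eta H+\eta^{2-k}s),\qquad \norm{\nabla\xi}_{H^{k-2}}\le C_k(e^{-c_0\Phi}H+1),\\
\norm{\nabla Q}_{H^{k-2}}\le C_ks^ke^{-c_0\Phi}(H+s).
\end{gather*}
Choosing $\eta=s^{-k-5}$, we obtain
\begin{equation}\label{Rbd}
\norm R_{L^2}\le C_k(s^{-5}H+s^{n_k}).
\end{equation}

\step{The energy inequality}
Let $\Omega=\operatorname{diag}(I,s^{-2})$ in the splitting $(V',V^m)$. This matrix commutes with $A^\mu$. Put
\[
\mathsf e=V\cdot\Omega\Ac V\ge c\bigl(\kappa|V'|^2+s^{-2}|V^m|^2\bigr),\qquad E=\sum_{|\alpha|=k}\int_{B(s)}\mathsf e\,dx .
\]
By \eqref{rate}, $H^2\le C_ks^2E/\kb\le C_ks^3\lambda E$. The energy identity is
\[
\partial_s\mathsf e+\partial_i(JV\cdot\Omega A^iV)=V\cdot\bigl(\partial_s(\Omega\Ac)+\partial_i(J\Omega A^i)\bigr)V-2V\cdot\Omega\Bc V+2V\cdot\Omega R .
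\]
Lemma \ref{lem:tube}(b) and $Y\ge ce^{-\eps s/h}$ give $|F'|\le C(Y+|Q|)$. The terms containing $\partial_s\xi_i=\partial_iJ$ cancel in the first bracket, and $\partial_s\Omega\le0$. So the first term on the right is at most $C\eps(Y+|Q|)\,\mathsf e/\kappa$.

Next, $|G'|+|\partial_yG|\le CY$ and $G^m=1$, while $A^\mu$ and $\theta$ do not depend on $m$. Therefore
\[
|(\Bc V)'|\le C\bigl(\eps(Y+|Q|)+\kappa Y\bigr)|V'|+C\eps\kappa Y|V^m|,\qquad |(\Bc V)^m|\le C(\eps+\kappa)|V'| .
\]
It follows that
\[
|V\cdot\Omega\Bc V|\le C\Bigl(\frac{\eps(Y+|Q|)}\kappa+(1+\eps s)Y+\frac1s+\frac\eps{s\sqrt\kappa}\Bigr)\mathsf e .
\]
Now $(1+\eps s)Y\le C(1+\eps s)^{-2}=C\Phi'$ and $|Q|\le1/s$, and $\kappa\ge c$ in the fast case. Both terms are thus bounded by $C\lambda\mathsf e$, with $C$ independent of $k$. The boundary flux has a favourable sign by \eqref{lateral}. Using \eqref{Rbd} and $s^{n_k}H\le s^{-5}H^2+s^{2n_k+5}$, and enlarging $n_k$, we arrive at
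\[
E'\le(C+C_ks^{-2})\lambda E+C_ks^{n_k}.
\]
At $s=s_0$, we have $1/J\le Ce^{s_0/c_0}$ and $s_0\le2\Phi(s_0)$. Hence $E(s_0)\le C_ks_0^2e^{C\Phi(s_0)}$. Gr\"onwall's inequality, \eqref{rate} and \eqref{recover} now give the lemma.
\end{proof}

\subsubsection{Lower order estimates}
Let $f=(\nabla W,\xi)$. Both $J$ and $\Ec$ contain the factor $N$, so
\[
\norm J_{C^{n+1}}+\norm\Ec_{C^n}\le C(n)\,e^{-c_0\Phi}\bigl(1+\norm f_{C^{n+1}}\bigr)^{d_n},
\]
where $d_n$ depends only on $n$. The Gagliardo--Nirenberg inequality gives
\[
\norm f_{C^{n+1}}\le C_k\norm f_{L^\infty}^{1-\vartheta}\norm f_{H^{k-1}}^\vartheta,\qquad \vartheta=\frac{n+1}{k-1-d/2}.
\]
Choose $k=k(n)$ so large that $\vartheta<1$ and $d_n\vartheta(C_1+1)\le\frac12\min\{c_0,1\}$. Lemma \ref{lem:top} then yields
\begin{equation}\label{err}
\norm J_{C^{n+1}}+\norm\Ec_{C^n}\le C_ks^{-3}\kb^{-1/2},
\end{equation}
provided that $s_0\ge C_k$, or that we are in the fast case, where $\kb\ge c$.

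We fix $k_0=k(2)$ and take $s_0$ large. By \eqref{err} with $n=2$ and \eqref{rate},
\[
\int_{s_0}^s\bigl(\norm J_{C^3}+\norm\Ec_{C^2}\bigr)\le\delta .
\]
Hence $\norm{t(s)-t(s_0)}_{C^3}\le\delta$, $|\xi-\xi_*|\le2\delta$ and $\norm\xi_{C^2}\le M+1$.

It remains to integrate, at fixed $x$, the equation
\begin{equation}\label{ode}
\partial_sW=F(\eps W,\xi,0)+\Ec .
\end{equation}
We use Lemma \ref{lem:tube}(b), together with
\[
\int_0^\infty\eps e^{-\eps s/h}\,ds\le h,\qquad \int_0^se^{-\eps s'/h}\,ds'\le C\Phi(s).
\]
Comparison with $W_*$ gives
\begin{equation}\label{compare}
|\partial_s(W-W_*)|\le Ce^{-\eps s/h}\bigl(\eps|W-W_*|+|\xi-\xi_*|\bigr)+|\Ec| .
\end{equation}
Initially, $|W-W_*|\le\delta s_0+C\eps s_0^2\le C\delta\Phi$. Therefore $|W-W_*|\le C_0\delta\Phi$.

For $|\alpha|=l\ge1$, differentiating \eqref{ode} gives
\[
|\partial_s\partial^\alpha W|\le e^{-\eps s/h}\bigl(C\eps|\partial^\alpha W|+\Gamma_l\bigr)+|\partial^\alpha\Ec| .
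\]
Here $\Gamma_l$ depends only on $\norm\xi_{C^l}$ and on the derivatives of $\eps W$ of orders $1,\dots,l-1$. Since $\eps\Phi\le1$, induction on $l$ shows that $|\partial^\alpha W|\le C(M)\Phi$ for $l\le2$, where $C(M)$ does not depend on $M'$. In the fast case, the same induction works for every $l$, and together with \eqref{err} it proves \eqref{fastbd}.

We now choose $M'$ larger than twice the bounds just obtained for $\norm\xi_{C^2}$ and $\norm{\nabla W}_{C^1}/\Phi$. We choose $\delta_1<\min\{\sigma_1,1\}$, omitting $\sigma_1$ in the fast case, so that $(C_0+2)\delta_1\le\delta_0/2$. Then all of \eqref{boot} is strictly improved.

\subsubsection{Completion of the proof}
On a level set with $\kappa>0$, Lemma \ref{lem:std}(i) solves \eqref{sys} locally, and $\partial_t(\ell\cdot W)=1/J>0$ there. This gives local existence and local extension for \eqref{hod}. Let $s_*\le\eps^{-3}$ be maximal such that the solution exists for $s<s_*$ with $\kappa>0$ and \eqref{boot}.

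Suppose that $s_*<\infty$ and that $\kb$ stays bounded below. Then Lemma \ref{lem:top} bounds all $x$-derivatives, and \eqref{Fj} bounds the remaining ones. So the solution extends smoothly to $s_*$. It extends further unless $s_*=\eps^{-3}$. This proves (1).

In the slow case, Lemma \ref{lem:tube}(c) forces $\eps s_*\le\bar\sigma$, and hence $\kb\to0$ as $s\nearrow s_*$. The functions $W,t,\xi$ are Lipschitz by \eqref{boot} and \eqref{small}. They extend to $s_*$, and $\kappa(s_*,x_*)=0$ for some $x_*\in B(s_*)$. Since $\kappa$ has a single, simple zero along $y_*$, we get $|\eps s_*-\sigma_*|\le C_0\delta$ after enlarging $C_0$. The divergence of $v$ at fixed $t$ equals
\[
\partial_iv^i-\frac{\xi\cdot F^v}J=\partial_iv^i-\frac{|\xi|^2F^P+j\,\xi\cdot\tilde G^v}{\rho\beta J}.
\]
At $x_*$, the first term is bounded, $|\xi|^2F^P\ge c^3$, and $j,J\searrow0$. This proves (2). \qed

\section{Ignition fronts and their continuation}\label{sec:appl}

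Let $\Dc$ be the union of the sets $\{0\le t<\varphi(x)\}$ over all lenses $\{0\le t\le\varphi(x)\}$ of the solution of \eqref{ind} with data $W_0$. Then $\Dc=\{0\le t<\psi(x)\}$, and this defines the \emph{ignition time} $\psi$. Every compact subset of $\Dc$ lies strictly below the top of one such lens.

\subsection{Regular ignition fronts}

\subsubsection{Statement of the theorem}

\begin{definition}\label{def:reg}
The ignition time is \emph{regular at $x_0$} if the following hold on some ball $B$ centred at $x_0$.
\begin{enumerate}
\item The function $\psi$ is finite and smooth, and $|\nabla\psi|<\gamma^{-1/2}$.
\item For large $s$, there is a smooth function $t(s,x)<\psi(x)$ with $\partial_st>0$ such that $P+m=s$ at $(t(s,x),x)$.
\item Writing $W(s,x)$ for the value of $W$ at that point, we have for every $n$, as $s\to\infty$,
\[
\norm{t(s,\cdot)-\psi}_{C^n(B)}\to0,\qquad \norm{W(s,\cdot)-sF_0(\nabla\psi)}_{C^n(B)}=O(1).
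\]
\end{enumerate}
\end{definition}

At a regular point $\theta=-\log(\psi-t)+O(1)$, which is the rate of the ODE $\dot\theta=e^\theta$. Regularity is a property of \eqref{ind} and involves neither $\eps$ nor $h$.

\begin{thm}[Existence and stability of regular fronts]\label{thm:fronts}
\leavevmode
\begin{enumerate}
\item Let $\psi_0$ be smooth near $x_0$, with $|\nabla\psi_0(x_0)|<\gamma^{-1/2}$. There are smooth data whose ignition time is regular at $x_0$ and differs from $\psi_0$ by a constant near $x_0$.
\item Let $\psi$ be regular at $x_0$. There are a ball $B$ centred at $x_0$ and an integer $k$ with the following property. For every $\eta>0$, all smooth data sufficiently close to $W_0$ in $C^k$ have an ignition time $\tilde\psi$ which is regular throughout the interior of $B$ and satisfies $\norm{\tilde\psi-\psi}_{C^1(B)}\le\eta$.
\end{enumerate}
\end{thm}

Part (1) is of the same type as the constructions in \cite{Kich}; we prove it in the form required here. In part (2), the data need only be close on the base of a lens.

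\begin{rem}
Constant data have the regular front $\psi=e^{-\theta(W_0)}$. Now take any smooth profile $W_0$, and use the data $W_0(\omega x)$ on the torus dilated by $1/\omega$. By part (2) and compactness of the range of $W_0$, the front is regular everywhere for small $\omega$, with
\[
\psi(x)=e^{-\theta(W_0(\omega x))}+o(1),\qquad \nabla\psi=o(1).
\]
Thus the regularity hypothesis always holds in the regime of shallow gradients considered in \cite{Z80}.
\end{rem}

The next lemma connects the induction zone with the layer.

\begin{lemma}\label{lem:entry}
Let $\psi$ be regular at $x_0$, put $\xi_*=\nabla\psi(x_0)$, and fix $\delta>0$ and $k_0$. For each small $r$ there is $M$ such that the following holds for each large $s_0$. Suppose that $\eps\ge0$ is small enough and that the data are close enough to $W_0$ in $C^k$, where $k$ depends only on $k_0$ and $d$. Then the solution of \eqref{sys} exists on a lens based at $t=0$ whose interior contains a level set $\{s=s_0\}$ over $B_{2r}(x_0)$ on which \eqref{data} holds.

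For the data $W_0$ and each fixed $s\ge s_0$, the functions $t(s,\cdot)$ and $W(s,\cdot)$ converge in $C^\infty$, as $\eps\to0$, to those of Definition \ref{def:reg}.
\end{lemma}

\begin{proof}
Choose $r$ so that $\nabla\psi$ and $F_0(\nabla\psi)$ vary by at most $\delta/4$ on $B_{3r}(x_0)\subset B$. For large $s_0$, the solution of \eqref{ind} then satisfies \eqref{data} with strict inequalities and with $M$ independent of $s_0$. Its level sets are compact subsets of $\Dc$, and $\partial_ts>0$ on them. Lemma \ref{lem:std}(iii) and the implicit function theorem give both assertions.
\end{proof}

Whenever Theorem \ref{thm:layer} is applied to these data, the union of its lenses with the lens of Lemma \ref{lem:entry} is again a lens based at $t=0$.

\subsubsection{Proof of Theorem \ref{thm:fronts}}
\leavevmode

\step{Step 1: The Fuchsian system}
Let $\xi$ be a smooth vector field on $\T^d$ which equals $\nabla\psi_0$ near $x_0$ and satisfies $a=|\xi|^2<1/\gamma$. In the coordinates $(\varrho,x)$, where $\varrho=\psi_0(x)-t$, the equations \eqref{ind} read near $x_0$
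\[
-\Ac\,\partial_\varrho W+A^i\partial_iW=e^{\theta(W)}G .
\]
Here $A^\mu$ and $G$ are constant, $\Ac=A^0-\xi_iA^i>0$, and $\theta$ is linear. We solve this system on all of $\T^d$. Put
\[
b=\frac{(1,\xi,1-\gamma a,1-\gamma a)}{1-a},
\]
and choose a smooth $w(x)$ with $e^{\theta(w)}=(1-\gamma a)/(1-a)$. Then $\theta(b)=1$ and $\Ac b=e^{\theta(w)}G$. The ansatz $W=-b\log\varrho+w+Z$ leads to
\begin{equation}\label{fuchs}
\Ac\,\partial_\varrho Z-A^i\partial_iZ=-\frac1\varrho\bigl(e^{\theta(Z)}-1\bigr)\Ac b+A^i\partial_i(w-b\log\varrho).
\end{equation}
The map $Z\mapsto\theta(Z)b$ has eigenvalues $0$ and $1$. So $\varrho\partial_\varrho+b\,\theta(\cdot)$ is invertible on $\varrho^l$ times polynomials in $\log\varrho$, for every $l\ge1$. Solving order by order gives
\[
Z_n=\sum_{l=1}^n\varrho^lz_l(\log\varrho,x),
\]
with $z_l$ polynomial in $\log\varrho$, which satisfies \eqref{fuchs} up to an error $O(\varrho^{n-1})$ in every $H^k$.

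\step{Step 2: Existence}
Fix $k>d/2+1$. Solve \eqref{fuchs} towards increasing $\varrho$, with $Z=Z_n$ at $\varrho=\varrho_1>0$. As long as $\norm{Z_n}_{H^k}$ and $\norm{Z-Z_n}_{H^k}$ are at most $1$, the $H^k$ energy norm $\mathcal N$ of $Z-Z_n$ satisfies
\[
\mathcal N'\le\frac{C_k}\varrho\,\mathcal N+C_{k,n}\varrho^{n-1},
\]
where $C_k$ does not depend on $n$. For $n>C_k$, this gives $\mathcal N\le C_{k,n}'\varrho^n$ on an interval $[\varrho_1,\varrho_0]$, with $\varrho_0$ and $C'_{k,n}$ independent of $\varrho_1$. Letting $\varrho_1\searrow0$ along a subsequence yields a solution with $Z-Z_n=O(\varrho^n)$ in $H^k$.

The corresponding $L^2$ estimate for a difference shows that this solution is unique when $n$ is large. The solutions obtained for larger $k$ and $n$ therefore coincide with it for small $\varrho$, and their regularity persists up to $\varrho_0$. Thus $Z$ is smooth. By \eqref{fuchs}, all its derivatives with respect to $x$ and $\log\varrho$ are $O(\varrho^{1/2})$.

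Since $\ell\cdot b>0$, the relation $s=\ell\cdot W$ can be solved for large $s$:
\[
-\log\varrho=\frac{s-\ell\cdot w}{\ell\cdot b}+O(e^{-cs})\quad\text{in every }C^n .
\]
As $b/(\ell\cdot b)=F_0(\xi)$, the asymptotics of Definition \ref{def:reg} follow.

Finally, choose $c_1>\sqrt\gamma$ with $c_1|\nabla\psi_0(x_0)|<1$. Take a small backward cone of speed $c_1$, with tip slightly above $(\psi_0(x_0),x_0)$ and with a flat base in $\{0<\varrho<\varrho_0\}$. Translate time so that the base lies in $t=0$, and extend the data smoothly from the base to $\T^d$. The part of the open cone below the front lies in $\Dc$, and $W$ is unbounded at the front. This proves (1).

\step{Step 3: Stability}
Apply Lemma \ref{lem:entry} and Theorem \ref{thm:layer}(1) with $\eps=0$ and $\delta=\delta_1$; see Remark \ref{rem:zero}. Let $B=B_r(x_0)$. By \eqref{fastbd}, the perturbed level sets $t(s,\cdot)$ converge to a function $\tilde\psi$ in every $C^n(B)$, at the rate $s^{-2}$. Hence
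\[
\partial_s\bigl(W-sF_0(\nabla\tilde\psi)\bigr)=F_0(\xi)-F_0(\nabla\tilde\psi)+\Ec=O(s^{-2})\quad\text{in }C^n(B),
\]
which is integrable. The region below $\tilde\psi$ is covered by lenses, and $W$ is unbounded at $\tilde\psi$. So $\tilde\psi$ is the ignition time, and it is regular.

By \eqref{err} with $n=2$, we have $\norm{\tilde\psi-t(s_0,\cdot)}_{C^1}\le C_{k_0}s_0^{-2}$. We obtain $\norm{\tilde\psi-\psi}_{C^1(B)}\le\eta$ by first taking $s_0$ large and then the perturbation small. \qed

\subsection{Weak detonations and shocks}

\subsubsection{Statement of the theorems}
Call $x$ \emph{fast} if $\psi$ is regular at $x$ and $|\nabla\psi(x)|<1/\CJ$. Call it \emph{slow} if $\psi$ is regular at $x$ and $|\nabla\psi(x)|>1/\CJ$.

Near a fast point, the front is spacelike for the state $U_+(\nabla\psi)$, because $\kappa>0$ there. The non-reactive Euler equations therefore have a unique local smooth solution $U^b=(p,u,\rho)$ in $\{t\ge\psi\}$ with
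\[
U^b=U_+(\nabla\psi)\quad\text{on }t=\psi(x).
\]

\begin{thm}[Weak detonations]\label{thm:weak}
\leavevmode
\begin{enumerate}
\item Let $x_0$ be fast. There is a neighbourhood $\Oc$ of $(\psi(x_0),x_0)$ such that, for all small $\eps>0$, the solution of \eqref{euler} with data $W_0$ exists on a lens based at $t=0$ that contains $\Oc$. It is bounded on $\Oc$ uniformly in $\eps$. As $\eps\searrow0$,
\[
(p,u,\rho,Y)\longrightarrow
\begin{cases}(1,0,1,1)&\text{in }\Oc\cap\{t<\psi\},\\ (U^b,0)&\text{in }\Oc\cap\{t>\psi\},\end{cases}
\]
in $C^\infty$ on compact subsets.
\item Suppose that every $x$ with $\psi(x)<t_1$ is fast, and that $U^b$ exists and is smooth on $\{\psi(x)\le t<t_1\}$. Then the same conclusions hold with $\Oc=[0,t_2]\times\T^d$, for every $t_2<t_1$.
\end{enumerate}
\end{thm}

\begin{thm}[Shock formation]\label{thm:shock}
Let $x_0$ be slow. For all small $\eps>0$, there are points $(t_\eps,x_\eps)$, converging to $(\psi(x_0),x_0)$, with the following properties.
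\begin{enumerate}
\item The solution of \eqref{euler} with data $W_0$ is smooth on an increasing union of lenses based at $t=0$ that contains $[0,t_\eps)\times\{x_\eps\}$. It is bounded there uniformly in $\eps$.
\item As $t\nearrow t_\eps$, we have $\Div u(t,x_\eps)\to-\infty$, while $(p,u,\rho,Y)(t,x_\eps)$ has a limit. As $\eps\searrow0$, this limit tends to the sonic point of the Rayleigh line with $\xi=\nabla\psi(x_0)$, at which
\[
Y=1-\frac{(1-\gamma|\xi|^2)^2}{2(\gamma+1)h|\xi|^2}>0 .
\]
\item There is no $C^1$ solution with these data on $[0,t_\eps]\times\T^d$.
\end{enumerate}
\end{thm}

Two consequences are worth noting. First, Theorem \ref{thm:fronts} shows that fast and slow points both occur and that both persist under perturbations of $W_0$. This completes Theorem \ref{thm:informal}. Second, the lifespan $t^{\max}_\eps$ of the classical solution on $\T^d$ satisfies
\[
t_1\le\liminf_{\eps\to0}t_\eps^{\max}\le\limsup_{\eps\to0}t_\eps^{\max}\le t_{\mathrm{CJ}}:=\inf\{\psi(x):x\text{ is slow}\}
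\]
for every $t_1$ as in Theorem \ref{thm:weak}(2). In particular, if the front is fast and the burnt flow is smooth before the time $t_{\mathrm{CJ}}$, then $t_\eps^{\max}\to t_{\mathrm{CJ}}$.

\subsubsection{Proof of Theorem \ref{thm:weak}}
For part (1), let $\mathcal L=\{\psi\le t\le\psi+\eta(r_1^2-|x-x_0|^2)\}$ with $\eta$ and $r_1$ small. For part (2), let $\mathcal L=\{\psi\le t\le t_3\}$ with $t_2<t_3<t_1$. In both cases $\mathcal L$ is a lens for $U^b$, and its projection $\mathcal K$ to $\T^d$ is a compact set of fast points. If $\mathcal K$ is empty, Lemma \ref{lem:std}(iii) gives the result at once.

\step{Step 1: Existence up to the end of the layer}
Cover $\mathcal K$ by finitely many open balls $B_r(x_i)$ to which Lemma \ref{lem:entry} and Theorem \ref{thm:layer}(1) apply, with a common large $s_0$. Let $O$ be their union. In part (2), enlarge the lens of Lemma \ref{lem:entry} so that its interior also contains the compact set $[0,t_3]\times(\T^d\setminus O)\subset\Dc$.

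By uniqueness, the solutions on all these lenses fit together. The functions $t(s,x)$ agree on overlaps, because they agree at $s=s_0$ and $P+m$ increases with $t$. For small $\eps$, the solution thus exists over $O$ up to the spacelike graph
\[
t=\psi_\eps(x):=t(\eps^{-3},x).
\]
The physical variables are uniformly bounded there. On compact subsets of $\Dc$, $W$ converges smoothly to the solution of \eqref{ind}. By \eqref{scale}, this proves the convergence ahead of the front.

\step{Step 2: The state at the end of the layer}
The numbers $M_k$ are bounded uniformly in $\eps$. So \eqref{fastbd} gives
\[
\norm{t(s)-t(s_2)}_{C^n}\le C_ns_2^{-2}\qquad\text{for }s\ge s_2\ge s_0 .
\]
Let $\eps\to0$ with $s_2$ fixed, using Lemma \ref{lem:entry}, and then let $s_2\to\infty$. This shows that $\psi_\eps\to\psi$ in $C^\infty$.

Next we compare $y(s,x)$ with $y_{\nabla\psi(x)}(\eps s)$, starting from $s=s_2$. The inequality \eqref{compare}, with $\nabla\psi(x)$ in place of $\xi_*$, gives
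\[
|y(s,x)-y_{\nabla\psi(x)}(\eps s)|\le C\Bigl(\eps|W(s_2,x)|+\eps s_2+\sup_{s'\ge s_2}|\xi(s',x)-\nabla\psi(x)|+\eps\Bigr).
\]
Taking the same two limits shows that $(p,u,\rho)\to U_+(\nabla\psi)$ uniformly on $t=\psi_\eps$. Since $\eps\nabla W$ is bounded in every $C^n$, this convergence holds in $C^\infty$. On the same graph,
\[
\mu:=-\log Y=\frac{\eps^{-2}-\eps P}h\ge\mu_0:=\frac1{2h\eps^2},
\]
and the derivatives of $\mu$ along the graph are bounded.

\step{Step 3: The burnt region}
In the variables $(y',\mu)$, the equations are $D_t\mu=K$ together with the Euler equations for $y'$ with source term $hKe^{-\mu}(1/(\gamma T),0,1/T)$. Since $\theta<1/\eps$, the $y'$-derivatives of $K$ of order $n$ are $O(\eps^{-n}e^{1/\eps})$.

Put $\zeta=e^{-2/\eps}\mu$. Replace $e^{-\mu}$ in the source by $\chi(\mu-\mu_0)e^{-\mu}$, where $\chi$ is smooth, vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. As a function of $(y',\zeta)$, the modified source has derivatives of order $n$ bounded by $C_ne^{(2n+2)/\eps-\mu_0}$, which tends to $0$. The right side of $D_t\zeta=e^{-2/\eps}K$ also tends to $0$ in $C^\infty$.

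Change time to $t-(\psi_\eps-\psi)(x)$. The coefficients and data of the modified system then converge in $C^\infty$ to those of the non-reactive Euler equations coupled to $D_t\zeta=0$, with data $(U_+(\nabla\psi),0)$ on $t=\psi$. Lemma \ref{lem:std}(iii) gives a solution on $\mathcal L$, with its top lowered by an arbitrarily small amount, which converges smoothly to $(U^b,0)$.

Backward particle paths reach the base of the lens, and $D_t\mu\ge0$. So $\mu\ge\mu_0$ throughout, and the cut-off is inactive. We have therefore solved \eqref{euler}, and $Y=e^{-\mu}\to0$ in $C^\infty$. The graph $t=\psi_\eps$ is non-characteristic, so this solution joins smoothly to that of Step 1. Their union covers a fixed neighbourhood of $(\psi(x_0),x_0)$ in part (1), and $[0,t_2]\times\T^d$ in part (2). \qed

\subsubsection{Proof of Theorem \ref{thm:shock}}
Let $\xi_*=\nabla\psi(x_0)$ and $\delta\in(0,\delta_1]$. Apply Lemma \ref{lem:entry} with $r\le\delta$, and with $s_0$ so large that the level set $s=s_0$ lies within $\delta$ of $t=\psi$ for small $\eps$. Theorem \ref{thm:layer}(2) then gives a point
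\[
(t_\eps,x_\eps)=(t(s_*,x_*),x_*)
\]
at which $\Div u=\eps\Div v$ tends to $-\infty$. This point lies within $C\delta$ of $(\psi(x_0),x_0)$. The state there lies within $C\delta$ of $y_*(\sigma_*)$, and the physical variables are uniformly bounded on all the lenses involved. Letting $\delta\to0$ sufficiently slowly as $\eps\to0$ proves (1) and (2).

Suppose that a $C^1$ solution existed on $[0,t_\eps]\times\T^d$. The intersection of each of our lenses with $\{t\le t_\eps\}$ is a lens. By Lemma \ref{lem:std}(ii), the two solutions would agree on $[0,t_\eps)\times\{x_\eps\}$, where $\Div u$ is unbounded. This contradiction proves (3). \qed

\appendix

\section{Cauchy problem for symmetric hyperbolic systems}\label{app}

Consider $A^\mu(t,x,U)\partial_\mu U=f(t,x,U)$, with smooth coefficients, symmetric $A^\mu$ and $A^0>0$. The following statements are the local forms of the classical existence, uniqueness and continuous dependence theorems; see \cite{Kato} and \cite[Ch.~2]{Majda}. They follow from the usual energy estimates, since the flux through a spacelike top boundary has a favourable sign.

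\begin{lemma}\label{lem:std}
\leavevmode
\begin{enumerate}[(i)]
\item Smooth data on a compact spacelike piece of a smooth graph are attained by a smooth solution in a neighbourhood of that piece.
\item On a lens of a solution $U$, every $C^1$ solution with the same data on the base equals $U$.
\item Let $\{\varphi_0\le t\le\varphi_1\}$ be a lens of $U$, let $\eta>0$ be small, and let $n\ge1$. There is $n'$, depending only on $n$ and $d$, with the following property. Suppose that $A^\mu$, $f$ and the data are replaced by smooth ones, with symmetric $A^\mu$, that are sufficiently close in $C^{n'}$ near the graph of $U$. Then the new problem has a smooth solution on $\{\varphi_0\le t\le\varphi_1-\eta\}$, and this set is a lens for it. The new solution tends to $U$ in $C^n$ as the perturbation tends to zero.
\end{enumerate}
\end{lemma}

\end{document}
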